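# Sharp quantitative stability of Sobolev inequalities under Ricci curvature lower bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nobili and Violo proved by compactness that almost extremal functions for the sharp Sobolev inequality under a lower Ricci bound are close to Aubin–Talenti bubbles built on a distance function. We prove the quantitative form of their theorem with the optimal rate: the gradient distance to the bubbles is at most a dimensional constant times the deficit to the power $1/N$. This holds on $\mathrm{RCD}(N-1,N)$ spaces and on $\mathrm{RCD}(0,N)$ spaces with Euclidean volume growth, for every real $N>2$. The exponent cannot be improved, even on smooth manifolds. As a corollary we obtain the quantitative Obata theorem with the optimal exponent.

## 1. Introduction

Throughout, $N>2$ is real and
$$q=\frac{2N}{N-2},\qquad p=q-1,\qquad A=\frac{q-2}{N}=\frac4{N(N-2)}.$$
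Metric measure spaces $(X,\mathsf d,m)$ have full support, and $d_o=\mathsf d(o,\cdot)$. A complete $n$-manifold with $\mathrm{Ric}\ge K$, equipped with any constant multiple of its volume, is an $\mathrm{RCD}(K,n)$ space.

On an $\mathrm{RCD}(N-1,N)$ space with $m(X)=1$, the sharp Sobolev inequality [Il, P, CM] says that, for nonconstant $u\in W^{1,2}(X)$,
$$\mathcal D(u):=\frac{A\|\nabla u\|_2^2+\|u\|_2^2-\|u\|_q^2}{A\|\nabla u\|_2^2}\ \ge 0. \tag{1.1}$$
On the round sphere the extremals are the multiples of the *bubbles*
$$U_{b,o}=\Big(\frac{\sqrt{1-b^2}}{1-b\cos d_o}\Big)^{\frac{N-2}2},\qquad b\in[0,1),\ o\in X .$$

On an $\mathrm{RCD}(0,N)$ space put $\mathrm{AVR}=\lim_{r\to\infty}m(B_r(x))/(\mathsf v_Nr^N)$, where $\mathsf v_N=\pi^{N/2}/\Gamma(\frac N2+1)$, and let $\sigma_N=(N+1)\mathsf v_{N+1}$. If $\mathrm{AVR}>0$, the sharp inequality [BK, NV1] says that, for $0\neq u\in L^q\cap W^{1,2}_{loc}$ with $|\nabla u|\in L^2$,
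$$\mathcal D(u):=1-\frac{(\sigma_N\mathrm{AVR})^{2/N}\|u\|_q^2}{A\|\nabla u\|_2^2}\ \ge0. \tag{1.2}$$

### Previous results

* On $\mathbb R^n$ and $\mathbb S^n$, Bianchi and Egnell [BE] bounded the distance to the extremals by the square root of the deficit.
* Nobili and Violo [NV2] proved, for both (1.1) and (1.2), that small deficit forces $u$ to be close to a bubble in the gradient norm. Their proof is by compactness and gives no rate. The noncompact result is extended to other Sobolev exponents, again qualitatively, in [NV4].
* For (1.1), Nobili and Violo [NV3] proved $\pi-\operatorname{diam}X\le C\mathcal D(u)^{1/N}$. Fathi and Violo [FV] proved that the *distribution* $u_\#m$ is within Wasserstein distance $C\mathcal D(u)^{1/2}$ of that of a bubble on the model space. Neither result estimates the distance from $u$ to a bubble on $X$.
* Nobili and Parise [NP] proved quantitative stability on a fixed closed manifold. Their constant and exponent depend on the manifold, and their extremals are not explicit.
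* For the linearized problem, Cavalletti, Mondino and Semola [CMS] proved
$$\|f-\sqrt{N+1}\cos d_o\|_2\le C\big(\|\nabla f\|_2^2-N\big)^{1/(6N+4)}$$
for some $o$, whenever $\int f=0$ and $\|f\|_2=1$. This holds on essentially non-branching $\mathrm{CD}(N-1,N)$ spaces with $N>1$. They left the sharp exponent open.

### New results

We use the norm $\|f\|_{W^{1,2}}^2=\|f\|_2^2+\|\nabla f\|_2^2$.

**Theorem A.** *Let $X$ be an $\mathrm{RCD}(N-1,N)$ space with $m(X)=1$. For every nonconstant $u\in W^{1,2}(X)$,*
$$\inf_{\pm,\,b,\,o}\big\|\,u\pm\|u\|_q\,U_{b,o}\big\|_{W^{1,2}}\le C_N\,\mathcal D(u)^{1/N}\,\|\nabla u\|_2 .$$

**Theorem B.** *Let $X$ be an $\mathrm{RCD}(0,N)$ space with $\mathrm{AVR}>0$. For every $u$ as in (1.2),*
$$\inf_{\alpha\in\mathbb R,\,b>0,\,o\in X}\Big\|\nabla\Big(u-\alpha\,(1+b\,d_o^2)^{-\frac{N-2}2}\Big)\Big\|_2\le C_N\,\mathcal D(u)^{1/N}\,\|\nabla u\|_2 .$$

Thus one may take $\delta=c\,\varepsilon^N$ in the two stability theorems of [NV2]. In Theorem A the error is measured against $\|\nabla u\|_2$ rather than $\|u\|_q$, so the estimate remains informative when $u$ is nearly constant. In Theorem B the constant does not depend on $\mathrm{AVR}$.

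**Corollary C.** *Let $X$ be as in Theorem A. Let $f\in W^{1,2}(X)$ satisfy $\int f=0$, $\|f\|_2=1$ and $\eta:=\|\nabla f\|_2^2-N\le1$. Then for some $o\in X$,*
$$\|f-\sqrt{N+1}\cos d_o\|_{W^{1,2}}\le C_N\,\eta^{1/N}.$$

**Theorem D.** *For every integer $N=n\ge3$, the exponent $1/n$ is optimal in all three statements. This is already so on smooth $n$-manifolds with sectional curvature $\ge1$ (for A and C) or $\ge0$ (for B).*

### Method

We replace $u$ by a nearby solution $v$ of $Lv=Kv^p$ with $K$ bounded and close to $1$, and we study $\phi=v^{-2/(N-2)}$. The integral identity of Obata [O], used for rigidity in [DGZ, NV2], bounds the trace-free Hessian of $\phi$ by a term which is a priori only of the order of the square root of the deficit. We identify that term as the derivative of the Sobolev quotient along $\phi\mapsto\phi+\lambda$. This gives a bound linear in the deficit.

As in Cheeger–Colding theory [CC], we then pass from an $L^2$ Hessian bound to a statement about distances. We do so by a comparison lemma for the eikonal equation, related to the integral estimates of Lin and Tadmor [LT]. Its exponent is strictly better than $1/N$, so the errors can be summed over all scales without loss.

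## 2. Setting and standard facts

Constants $C,c>0$ depend only on $N$, and $x\approx y$ means $cy\le x\le Cy$. We write $(f)_B$ for the $m$-average of $f$ over $B$. Inequalities for Laplacians are meant weakly.

For $\kappa\ge0$, a *$\kappa$-space* is an $\mathrm{RCD}((N-1)\kappa,N)$ space with $m(X)=\kappa^{-N/2}$ if $\kappa>0$, and $\mathrm{AVR}=1/\sigma_N$ if $\kappa=0$. Put
$$\ell=\pi/\sqrt\kappa\in(0,\infty],\qquad \mathsf c_\kappa(t)=\frac{1-\cos\sqrt\kappa t}{\kappa},\qquad \mathsf c_0(t)=\frac{t^2}2 .$$
Let $H=\{f\in L^q\cap W^{1,2}_{loc}:|\nabla f|\in L^2\}$, with Hilbert norm $\|f\|_H^2=A\|\nabla f\|_2^2+\kappa\|f\|_2^2$. Compactly supported Lipschitz functions are dense in $H$. Inequalities (1.1) and (1.2) both read
$$\|f\|_q\le\|f\|_H. \tag{2.1}$$
The *rescaling* $(\mathsf d,m,\kappa,f)\mapsto(\sigma\mathsf d,\sigma^Nm,\sigma^{-2}\kappa,\sigma^{-(N-2)/2}f)$ preserves this class of spaces and both norms.

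Put $L=-A\Delta+\kappa$. By (2.1), $G=L^{-1}:L^{q/p}\to H$ has norm at most $1$. For $f\ge0$ we have $Gf=\int_0^\infty e^{-\kappa t}P_{At}f\,dt$, where $P_t$ is the heat semigroup.

Besides first-order calculus on RCD spaces (see [NV2, §2]), we use the following facts.

**(F1) Volume** [St]. $X$ is proper and geodesic, $\operatorname{diam}X\le\ell$, and $r^{-N}m(B_r(x))$ is nonincreasing in $r$. Hence $m(B_r(x))\ge c\min(r,\ell)^N$.

**(F2) Sobolev–Poincaré inequality** [R, HK]. On a ball $B$ of radius $r$,
$$\|f-(f)_B\|_{L^q(B)}\le Cr\,m(B)^{-1/N}\|\nabla f\|_{L^2(B)}.$$
Moreover $H$ embeds compactly in $L^2_{loc}$.

**(F3) Heat kernel** [JLZ]. The kernel of $P_t$ satisfies
$$c\,e^{-C\mathsf d(x,y)^2/t}\le m(B_{\sqrt t}(x))\,\mathsf p_t(x,y)\le C\,e^{-c\,\mathsf d(x,y)^2/t}.$$
If $\Delta f\le g$ and $f,|\nabla f|,g$ have polynomial growth, testing with the heat kernel gives
$$P_tf\le f+\int_0^tP_sg\,ds. \tag{2.2}$$

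**(F4) Gradient estimate.** If $f\ge0$ and $|\Delta f|\le M$ on $B_{2r}(x)$, then $f$ is locally Lipschitz there, and on $B_r(x)$
$$|\nabla f|\le C\big(r^{-1}(f)_{B_{2r}(x)}+rM\big).$$
This is [J, Theorem 1.1] applied to $\tilde f=f+Mr^2$, which satisfies $|\Delta\tilde f|\le r^{-2}\tilde f$.

Suppose the hypotheses hold on all of $X$ and $f,|\nabla f|$ have polynomial growth. Then (F3) gives $(f)_{B_{2r}(x)}\le CP_{r^2}f(x)\le C(f(x)+Mr^2)$. Optimizing in $r$,
$$|\nabla f|^2\le CMf. \tag{2.3}$$

**(F5) Bochner inequality** [G2, Ha]. If $f$ is Lipschitz with compact support and $\Delta f\in L^\infty$, then $|\nabla f|^2\in W^{1,2}$ and $\nabla|\nabla f|^2=2\operatorname{Hess}f(\nabla f)$. If also $\Delta f\in W^{1,2}$, then
$$\tfrac12\Delta|\nabla f|^2-\langle\nabla f,\nabla\Delta f\rangle\ge\big|\operatorname{Hess}f-\tfrac{\Delta f}N\mathrm{Id}\big|^2+\tfrac{(\Delta f)^2}N+(N-1)\kappa|\nabla f|^2 .$$
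In [Ha] the first two terms on the right are replaced by $|\operatorname{Hess}f|^2+(\Delta f-\operatorname{tr}\operatorname{Hess}f)^2/(N-\dim X)$. That expression exceeds ours by a square.

**(F6) Laplacian comparison** [G1]. We have $|\nabla d_o|=1$ a.e., $\Delta d_o\le(N-1)/d_o$ away from $o$, and $\Delta\,\mathsf c_\kappa(d_o)\le N(1-\kappa\,\mathsf c_\kappa(d_o))$ on $X$.

**(F7) Stampacchia's lemma** [KS]. Let $y\ge0$ be nonincreasing, with $(k'-k)y(k')\le My(k)^p$ for $k_0\le k<k'\le k_1$. If $k_1-k_0\ge CMy(k_0)^{p-1}$, then $y(k_1)=0$.

Sections 3–8 prove the following statement.

**Proposition 2.1.** *There is $\varepsilon_0=\varepsilon_0(N)>0$ with the following property. Let $X$ be a $\kappa$-space, and let $u\ge0$ be a nonconstant Lipschitz function with compact support and $\|u\|_q=1$. Put $a=\sqrt A\|\nabla u\|_2$, and suppose that*
$$\|u\|_H^2-1\le\delta:=a^2\varepsilon^N,\qquad0<\varepsilon\le\varepsilon_0 .$$
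*Then, after a rescaling, $\kappa<1$ and there is $o\in X$ with*
$$\Big\|u-\big(1+\tfrac{1-\kappa}2\,\mathsf c_\kappa(d_o)\big)^{-\frac{N-2}2}\Big\|_H\le Ca\varepsilon .$$

We decrease $\varepsilon_0$ finitely many times without comment. Since $a^2\le1+a^2\varepsilon^N$, we have $a^2\le2$.

## 3. Replacing $u$ by the solution of an equation

**Lemma 3.1.** *There is a positive $v\in H$ with $Lv=Kv^p$ such that, with $\nu=v^qm$,*
$$\|v-u\|_H\le2\sqrt\delta,\qquad\|v\|_H^2-\|v\|_q^2\le9\delta, \tag{3.1}$$
$$2^{-p}\le K\le2^p,\qquad|K-1|\le Ca,\qquad\|K-1\|_{L^q(\nu)}\le C\sqrt\delta. \tag{3.2}$$
*The functions $v$ and $\Delta v$ are bounded and Lipschitz, and $v$ attains its maximum.*

*Proof.* By convexity, $\|u+h\|_q^2\ge1+2\int u^ph$. So for $h\in H$,
$$0\le\|u+h\|_H^2-\|u+h\|_q^2\le\delta+2\langle u-Gu^p,h\rangle_H+\|h\|_H^2. \tag{3.3}$$
Taking $h=Gu^p-u$ gives $\|u-Gu^p\|_H\le\sqrt\delta$.

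For $f\in H$, let $\pi_f(x)$ be the point of the interval $[(1-\frac a4)f_+(x),(1+\frac a4)f_+(x)]$ nearest to $u(x)$. Put $\mathcal Tf=G(\pi_f^p)$. We always have $|\pi_f-u|\le|f-u|$. Where $\pi_f\ne u$ we have $|u-f_+|>\frac a4f_+$, and so $\max(u,\pi_f)\le C|f-u|/a$. Therefore $|\pi_f^p-u^p|\le Ca^{1-p}|f-u|^p$, and
$$\|\mathcal Tf-u\|_H\le\sqrt\delta+Ca^{1-p}\|f-u\|_H^p .$$
Since $\sqrt\delta/a=\varepsilon^{N/2}$ is small, $\mathcal T$ maps the closed ball of radius $2\sqrt\delta$ about $u$ into itself.

This ball is convex, and it is compact and metrizable in the weak topology. If $f_j\rightharpoonup f$ in it, then every subsequence has a further subsequence converging a.e., by (F2). Hence $\pi_{f_j}^p\rightharpoonup\pi_f^p$ in $L^{q/p}$, and $\mathcal T$ is weakly continuous. The Schauder–Tychonoff theorem gives a fixed point $v$. It is nonzero, hence positive by the formula for $G$.

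Put $K=(\pi_v/v)^p$. Then $2^{-p}\le K\le 2^p$ and $|K-1|\le C\min(a,|u-v|/v)$, which gives (3.2). The second bound in (3.1) is (3.3) with $h=v-u$.

To see that $v$ is bounded, test the equation with $z=(v-k)_+$ and put $y(k)=m(v>k)^{1/q}$. This gives
$$\|z\|_q^2\le C\|z\|_q^q+Ck^p\|z\|_q\,y(k)^p .$$
For $k\ge k_0$ with $k_0$ large, the first term on the right is absorbed. Thus $(k'-k)y(k')\le Ck_0^py(k)^p$ for $k_0\le k<k'\le2k_0$. Since $k_0y(k_0)\to0$ as $k_0\to\infty$, (F7) gives $v\le2k_0$ for some $k_0$.

By (F4), $v$ is Lipschitz, and hence so is $A\Delta v=\kappa v-\pi_v^p$. If $X$ is noncompact, a Lipschitz function in $L^q$ tends to zero at infinity by (F1). So the maximum is attained. ∎

Note that $\nu(X)$ is close to $1$ and $\|\nabla v\|_2\approx a$. Put
$$\mathcal E(f,\zeta)=A\int v^2\langle\nabla f,\nabla\zeta\rangle\,dm,\qquad\mathcal E(f)=\mathcal E(f,f).$$
Let $\mathcal F$ be the class of bounded $f\in W^{1,2}_{loc}$ with $\mathcal E(f)<\infty$.

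**Lemma 3.2.** *If $f\in\mathcal F$ and $\bar f$ is a median of $f$ with respect to $\nu$, then $\|f-\bar f\|_{L^q(\nu)}^2\le C\mathcal E(f)$.*

*Proof.* Treating $(f-\bar f)_\pm$ separately, we may assume $\bar f=0$ and $\nu(f\neq0)\le\nu(X)/2$. Both $vf$ and $vf^2$ lie in $H$. By (2.1),
$$\|f\|_{L^q(\nu)}^2\le\|vf\|_H^2=\mathcal E(f)+\langle v,vf^2\rangle_H=\mathcal E(f)+\int Kf^2d\nu .$$
The last integral is at most $\big((\nu(X)/2)^{2/N}+\|K-1\|_{L^{N/2}(\nu)}\big)\|f\|_{L^q(\nu)}^2$. By (3.2), $K-1$ is bounded and small in $L^q(\nu)$, so this factor is at most $1-c$. ∎

## 4. Pointwise bounds

Rescale so that $\max v=v(o)=1$. From now on write
$$d=d_o,\qquad\omega=1+d,\qquad B_r=B_r(o),\qquad\phi=v^{-2/(N-2)}\ge1 .$$
For any positive function $\varphi$, the chain rule gives
$$L\big(\varphi^{-\frac{N-2}2}\big)=\Big(\kappa\varphi^2+\tfrac2N\varphi\Delta\varphi-|\nabla\varphi|^2\Big)\varphi^{-\frac{N+2}2}. \tag{4.1}$$
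Thus $K=\kappa\phi^2+\frac2N\phi\Delta\phi-|\nabla\phi|^2$, and $\nu=\phi^{-N}m$.

**Lemma 4.1.** *We have $\kappa\omega^2\le C$, and $m(B_r)\le Cr^N$ for $r\ge1$. Moreover*
$$\phi\approx\omega^2,\qquad|\Delta\phi|\le Ca,\qquad|1-\kappa|\le Ca, \tag{4.2}$$
$$|\nabla\phi|^2\le Ca(\phi-1),\qquad\phi-1\le Ca\,d^2,\qquad|\nabla\phi|\le Ca\,d. \tag{4.3}$$

*Proof.* Since $m(X)\ge\nu(X)\ge\frac12$, we have $\kappa\le C$. With $d\le\ell$ this gives $\kappa\omega^2\le C$. Now $|\Delta v|\le C$, so by (F4), $v\ge\frac12$ on some ball $B_c$. Hence $m(B_c)\le C$, and (F1) gives $m(B_r)\le Cr^N$ for $r\ge1$.

*Lower bound for $v$.* We have $v\ge c\,G\mathbf 1_{B_c}$. Keeping only the times $t\in[\omega^2,2\omega^2]$ in the formula for $G$ and using (F3), we get $v\ge c\,\omega^{2-N}$.

*Upper bound for $v$.* Let
$$h=G\big(e^{-\kappa}\mathsf p_A(o,\cdot)\big)=\int_1^\infty e^{-\kappa t}\,\mathsf p_{At}(o,\cdot)\,dt .$$
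By (F1) and (F3), $h\le C\omega^{2-N}+C\kappa^{(N-2)/2}\le C\omega^{2-N}$, and $h\ge c$ on $B_1$.

For $0<\tau\le1$ put $h_\tau=h+\tau v$ and $f=\log(v/h_\tau)$. Then $-C\le f\le\log(1/\tau)$ and $f\in\mathcal F$. Also $|f|\le C$ on $B_1$. For $0\le\zeta\in\mathcal F$, expanding the gradients gives Picone's identity
$$\mathcal E(f,\zeta)+A\int\zeta v^2|\nabla f|^2dm=\langle v,v\zeta\rangle_H-\langle h_\tau,v^2\zeta/h_\tau\rangle_H .$$
Since $Lh_\tau\ge0$, the right side is at most $2^p\int\zeta\,d\nu$.

Taking $\zeta=1$ gives $\mathcal E(f)\le C$. Since $\nu(B_1)\ge c$, Lemma 3.2 then gives $|\bar f|\le C$. Next take $\zeta=(f-k)_+$ with $k\ge\bar f$. Lemma 3.2 gives $\|\zeta\|_{L^q(\nu)}\le C\nu(f>k)^{p/q}$, so $f\le C$ by (F7). Letting $\tau\to0$ yields $v\le Ch$.

Thus $v\approx\omega^{2-N}$ and $|\Delta v|\le C\omega^{-N}$. Applying (F4) at $x$ with $r=\omega(x)/4$ gives $|\nabla v|\le C\omega^{1-N}$. Hence $\phi\approx\omega^2$ and $|\nabla\phi|\le C\omega$, and the formula for $K$ gives $|\Delta\phi|\le C$. This proves (4.2) when $a\ge\frac12$.

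*The case $a<\frac12$.* Here $\kappa\|u\|_2^2\ge\frac34$, so $\kappa>0$ and $\kappa\|v\|_2^2\ge\frac12$. Fix an exponent $s$ with $\max(2,\frac N{N-2})<s<q$. Then $\|v\|_s\le C$, and Hölder's inequality gives $\kappa\|v\|_2^2\le C\kappa^{N/s-N/q}$. Therefore $\kappa\approx1$ and $v\approx1$.

Let $v_0=m(X)^{-1/q}$, so that $v_0^{p-1}=\kappa$, and put $z=v-v_0$. From (F2) and $|\|v\|_q-1|\le Ca$ we get $\|z\|_q\le Ca$. The equation gives
$$A|\Delta z|=v\,|Kv^{p-1}-v_0^{p-1}|\le C(a+|z|).$$
Applying (F4) to $z+\|z\|_\infty$ gives $|\nabla z|\le C(a+\|z\|_\infty)$. If $\|z\|_\infty\ge a$, it follows that $|z|\ge\frac12\|z\|_\infty$ on a ball of radius $c$, so $\|z\|_\infty\le C\|z\|_q$. In either case $|z|+|\nabla v|+|\Delta v|\le Ca$. Since $z(o)=1-v_0$, this proves (4.2).

Finally, (2.3) applied to $\phi-1$ gives the first bound in (4.3). So $\sqrt{\phi-1}$ is $C\sqrt a$-Lipschitz. It vanishes at $o$, and the other two bounds follow. ∎

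## 5. A Hessian estimate linear in the deficit

Define
$$E=\operatorname{Hess}\phi-\frac{\Delta\phi}N\mathrm{Id},\qquad D=\int\phi^{1-N}|E|^2dm,$$
$$Q=\frac{\Delta\phi}N+\kappa\phi,\qquad S=\frac{1+\kappa\phi^2+|\nabla\phi|^2}{2\phi}.$$
Fact (F5) applies locally to $\phi$. Indeed, let $\chi$ be smooth and vanish near $0$. The first part of (F5), applied to such functions $\chi(v)$, shows that $|\nabla v|^2\in W^{1,2}_{loc}$. Then $\Delta\chi(v)\in W^{1,2}$, and $\chi(v)$ can be made equal to $\phi$ on any given bounded set.

The functions $Q$ and $S$ are bounded, and direct computation gives
$$Q-S=\frac{K-1}{2\phi},\qquad\phi\nabla S=E(\nabla\phi)+(Q-S)\nabla\phi. \tag{5.1}$$
By (3.2) and (4.3), this implies
$$\int v^2|\nabla S|^2\,\frac{\omega^2}{d^2}\,dm\le Ca^2(D+\delta). \tag{5.2}$$

**Lemma 5.1.** $D\le C\delta$.

*Proof.* For $\lambda\in[0,1]$ put
$$\phi_\lambda=\phi+\lambda,\qquad v_\lambda=\phi_\lambda^{-(N-2)/2},\qquad\nu_\lambda=\phi_\lambda^{-N}m\approx\nu .$$
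By (4.1), $Lv_\lambda=K_\lambda v_\lambda^p$ with $K_\lambda=K+2\lambda Q+\kappa\lambda^2$. Set
$$J_\lambda=\frac{\Delta\phi}N-\frac{|\nabla\phi|^2}{\phi_\lambda}=\frac{K_\lambda}{\phi_\lambda}-Q-\kappa\lambda .$$
Then $NJ_\lambda\phi_\lambda^{-N}=\operatorname{div}(\phi_\lambda^{-N}\nabla\phi)$. Integrating by parts, with the decay from Lemma 4.1 when $\kappa=0$, we get
$$\int J_\lambda\,d\nu_\lambda=0,\qquad\frac N2\int\kappa\,\phi_\lambda^2J_\lambda\,d\nu_\lambda=-\int\kappa\,\phi_\lambda^{1-N}|\nabla\phi|^2dm. \tag{5.3}$$

Test (F5) with $W(\phi)$, where $W\ge0$ is smooth and vanishes for large arguments. Integration by parts gives
$$\int W|E|^2\le\int\Big[\tfrac{N-1}NW(\Delta\phi)^2+\tfrac32W'|\nabla\phi|^2\Delta\phi+\tfrac12W''|\nabla\phi|^4-(N-1)\kappa W|\nabla\phi|^2\Big].$$
Take $W(t)=(t+\lambda)^{1-N}\chi(t/R)$ with a standard cutoff $\chi$, and let $R\to\infty$. By Lemma 4.1, the integrand on the right is dominated by $C\omega^{2-2N}\in L^1$. In the limit, its first three terms add up to
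$$\tfrac{N(N-1)}2\,(K_\lambda-\kappa\phi_\lambda^2)\,J_\lambda\,\phi_\lambda^{-N}.$$
Using (5.3) for the fourth term, we obtain
$$cD\le\int K_\lambda J_\lambda\,d\nu_\lambda. \tag{5.4}$$

In particular $D<\infty$, so $S\in\mathcal F$. Let $\bar S$ be a $\nu$-median of $S$. Lemma 3.2, (5.1) and (5.2) give
$$x:=\|Q-\bar S\|_{L^2(\nu)}\le C\sqrt{D+\delta}.$$
Let $\bar K_\lambda=\|v_\lambda\|_H^2/\|v_\lambda\|_q^q\approx1$ be the $\nu_\lambda$-mean of $K_\lambda$, and put $k_\lambda=K_\lambda-\bar K_\lambda$. The formula for $K_\lambda$ gives $\|k_\lambda\|_{L^2(\nu_\lambda)}\le C\sqrt\delta+2\lambda x$. Since $J_\lambda$ and $k_\lambda$ have mean zero,
$$\int K_\lambda J_\lambda\,d\nu_\lambda=\int\frac{k_\lambda^2}{\phi_\lambda}d\nu_\lambda-\int k_\lambda(Q-\bar S)\,d\nu_\lambda+\bar K_\lambda\int\frac{k_\lambda}{\phi_\lambda}d\nu_\lambda .$$
The first two terms are at most $C(\delta+\sqrt{\delta D}+\lambda D)$.

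For the third term, consider the Sobolev quotient $Y(\lambda)=\|v_\lambda\|_H^2/\|v_\lambda\|_q^2$. Since $\partial_\lambda v_\lambda=-\frac{N-2}2v_\lambda/\phi_\lambda$,
$$Y'(\lambda)=-\frac{N-2}{\|v_\lambda\|_q^2}\int\frac{k_\lambda}{\phi_\lambda}d\nu_\lambda .$$
So (5.4) gives $-Y'(\lambda)\ge cD-C\delta$ on some interval $[0,\lambda_0]$, with $\lambda_0=\lambda_0(N)>0$. On the other hand, $Y(0)\le1+C\delta$ by (3.1), and $Y(\lambda_0)\ge1$ by (2.1). Integrating over $[0,\lambda_0]$ proves the lemma. ∎

Put $S_0=\frac{1+\kappa}2$, $\Sigma=(S-S_0)/a^2$ and $F(y)=(y-1)(1-\kappa y)$. The definition of $S$ becomes the approximate eikonal equation
$$|\nabla\phi|^2=F(\phi)+2a^2\phi\,\Sigma. \tag{5.5}$$
Lemma 4.1 gives $|F(\phi)|\le Ca^2d^2$. With (4.3), (5.2) and Lemma 5.1, we obtain
$$|\Sigma|\le C\min(d,1)^2,\qquad\int v^2|\nabla\Sigma|^2\frac{\omega^2}{d^2}\,dm\le C\varepsilon^N. \tag{5.6}$$
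Set
$$\beta=\frac{N-2}N,\qquad\gamma=\frac1{q+N-1}.$$
We will use the relations $q+N=Nq/2$, $\beta(q+N)=N$ and $0<\gamma<\min(1,\frac N2-1)$.

**Lemma 5.2.** *For each $r\ge\varepsilon$, we have $|\Sigma|\le\tau+g$ on $B_r$, where the constant $\tau$ and the function $g\ge0$ can be chosen as follows.*

*(a) If $r\le R$, where $R\ge1$ is fixed and the constants may depend on $R$:*
$$\tau\le Cr^2(\varepsilon/r)^{1+\gamma},\qquad\int_{B_r}(g/r^2)^q\le Cr^N(\varepsilon/r)^{q+N}.$$

*(b) If $r\ge1$:*
$$\tau\le C\varepsilon,\qquad\int_{B_r}g^q\le Cr^N(\varepsilon r^\beta)^{q+N}.$$

*Moreover, $(|\Sigma|)_{B_r}\le C\varepsilon(1+r)^{(N-2)/2}$ for all $r>0$.*

*Proof.* (a) Take $\tau=|(\Sigma)_{B_r}|$ and $g=|\Sigma-(\Sigma)_{B_r}|$. By (5.6), $\|\nabla\Sigma\|_{L^2(B_r)}\le Cr\varepsilon^{N/2}$. Then (F1) and (F2) give $\|g\|_{L^q(B_r)}\le Cr\varepsilon^{N/2}$, which is the bound on $g$. By doubling, this implies
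$$|(\Sigma)_{B_r}-(\Sigma)_{B_{r/2}}|\le Cr^2(\varepsilon/r)^{N/2}\le C\varepsilon^{1+\gamma}r^{1-\gamma}.$$
Sum over the radii $r,r/2,\dots$ down to a radius in $[\varepsilon,2\varepsilon)$. On that last ball $|\Sigma|\le C\varepsilon^2$. The bound on $\tau$ follows.

(b) Let $\bar\Sigma$ be a $\nu$-median, $\tau=|\bar\Sigma|$ and $g=|\Sigma-\bar\Sigma|$. Lemma 3.2 gives $\|g\|_{L^q(\nu)}\le C\varepsilon^{N/2}$. Since $m\le Cr^{2N}\nu$ on $B_r$, the bound on $g$ follows. By (a), $\tau\le|(\Sigma)_{B_1}|+C\varepsilon^{N/2}\le C\varepsilon$.

For the last claim, use (5.6) when $r<\varepsilon$. Otherwise use (a), (b), (F1) and Hölder's inequality, recalling that $\ell\ge c$ and that $B_r=X$ for $r>\ell$. ∎

**Lemma 5.3.** *We have $1-\kappa\approx a$. If $\kappa>0$, then $\max\phi\le\kappa^{-1}+Ca\varepsilon\ell^{2+\beta}$.*

*Proof.* Integrate (5.5) against $\nu$, using $F(\phi)\le(1-\kappa)_+(\phi-1)$. The left side is a constant multiple of $\|\nabla v\|_2^2\approx a^2$. By Lemma 4.1, $\int(\phi-1)d\nu\le Ca$. By Lemma 5.2,
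$$\int\phi|\Sigma|\,d\nu\le C\varepsilon\sum_{j\ge0}2^{-j(N-2)/2}\le C\varepsilon .$$
So $ca^2\le Ca(1-\kappa)_++Ca^2\varepsilon$. Together with (4.2), this proves the first claim.

Suppose $\max\phi=\kappa^{-1}+2a\ell^2y$ with $y>0$. By (4.3), $y\le C$, and $\phi\ge\kappa^{-1}+a\ell^2y$ on a ball of radius $c\ell y$. On that ball $-F(\phi)/\phi\ge(1-\kappa)\pi^2ay$, so $\Sigma\ge cy$ by (5.5). Apply Lemma 5.2(b) with $r=2\ell$. Either $y\le C\varepsilon$, or
$$y^q(\ell y)^N\le C\ell^N(\varepsilon\ell^\beta)^{q+N}.$$
In both cases $y\le C\varepsilon\ell^\beta$. ∎

## 6. A comparison lemma for the eikonal equation

**Lemma 6.1.** *For every $\Lambda\ge1$ there is $\Theta=\Theta(N,\Lambda)$ with the following property. Let $f,h$ be $\Lambda$-Lipschitz functions on a $\kappa$-space. Let $t,M\in\mathbb R$, $0<r\le\ell$ and $0<s\le1/(4\Theta)$, and suppose $\Omega=\{t<f<t+2r\}$ is bounded. Let $\mathsf e=\Lambda s+g$, where $g\ge0$ and*
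$$\int_\Omega g^q\le\Lambda r^Ns^{q+N-1}.$$
*Assume that*

1. *$\Delta f\le\Lambda/r$ and $|\nabla f|^2\ge1-\mathsf e$ on $\Omega$;*
2. *$|\nabla h|^2\le1+\mathsf e$ on $\Omega\cap\{M<h-f<M+6\Theta sr\}$;*
3. *$h-f\le M$ on $\{f=t\}$.*

*Then $h-f\le M+6\Theta sr$ on $\{t\le f\le t+r\}$.*

*Proof.* By rescaling and subtracting a constant from $f$ and $h$, we may assume $r=1$ and $t=0$. Let $\Theta\ge2\Lambda$ and $\sigma=\Theta s\le\frac14$. Since $(\mathsf e-\sigma)_+\le(g-s)_+\le s^{1-q}g^q$,
$$I:=\int_\Omega(\mathsf e-\sigma)_+\le\Lambda s^N .$$

On $\Omega$ define $z=\min\{(h-f-M-2\sigma f)_+,\sigma\}$. Where $0<z<\sigma$, hypothesis 2 applies, and
$$\langle\nabla f,\nabla z\rangle\le\tfrac12|\nabla h|^2-(\tfrac12+2\sigma)|\nabla f|^2\le2(\mathsf e-\sigma)_+ .$$
Elsewhere $\nabla z=0$ a.e.

Suppose that $t_*=f(x)\in[0,1]$ and $(h-f)(x)>M+6\sigma$ at some point $x$. On $B'=B_{\sigma/\Lambda}(x)$ we have $|f-t_*|<\sigma$ and $h-f>M+4\sigma$. By hypothesis 3 and connectedness, $f>0$ on $B'$. So $B'\subset\Omega$, and $z=\sigma$ on $B'$.

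Let $\chi$ be the continuous function equal to $1$ on $(-\infty,t_*-\sigma]$, equal to $0$ on $[t_*+\sigma,\infty)$, and affine in between. Put $W(y)=e^{-2\Lambda y}\chi(y)$. The function $zW(f)\ge0$ is Lipschitz and vanishes on $\partial\Omega$. Testing $\Delta f\le\Lambda$ with it gives
$$0\le\int_\Omega W\langle\nabla f,\nabla z\rangle+z\big(W'|\nabla f|^2+\Lambda W\big).$$
We have $W'\le0$ and $z|W'|\le\Lambda$. Also
$$|\nabla f|^2\ge\tfrac12-\tfrac12\mathbf 1_{\{\mathsf e>1/2\}}\ge\tfrac12-2(\mathsf e-\sigma)_+,\qquad\tfrac12W'+\Lambda W=-\frac{e^{-2\Lambda y}}{4\sigma}\mathbf 1_{\{|y-t_*|<\sigma\}}.$$
It follows that $\frac14e^{-4\Lambda}m(B')\le(2+2\Lambda)I\le4\Lambda^2s^N$. But (F1) gives $m(B')\ge c(\Theta s/\Lambda)^N$. This is a contradiction if $\Theta$ is large enough. ∎

## 7. Comparison of $\phi$ with the model profile

On $[0,\ell]$ define $\Phi=1+\frac{1-\kappa}2\mathsf c_\kappa$ and $\rho(t)=\min(t,\ell-t)$. Put $\psi=\Phi(d)$. Since $1-\kappa\approx a$,
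$$\Phi'^2=F(\Phi),\qquad\Phi'\approx a\rho,\qquad|\Phi''|\le Ca,\qquad\Phi(t)-1\approx at^2. \tag{7.1}$$
If $\kappa>0$, then $\Phi(\ell)=\kappa^{-1}$. By (F6),
$$|\nabla\psi|^2=F(\psi),\qquad\Delta\psi\le N(S_0-\kappa\psi). \tag{7.2}$$

**Proposition 7.1.** $|\phi-\psi|\le Ca\varepsilon\,d\,\omega^{1+\beta}$ *on $X$.*

*Proof.* Steps 1–3 prove the following two statements in parallel.

(i) $\phi-\psi\le Ca\varepsilon d\omega^{1+\beta}$.

(ii) $\psi-\phi\le Ca\varepsilon d\omega^{1+\beta}$, provided that
$$\phi-1\ge ca\,d^2\quad\text{on }\{d\ge C\varepsilon\}. \tag{7.3}$$

Step 4 deduces (7.3) from (i). The small constant $s_0\in(0,1)$ below is chosen separately for (i) and (ii). Until it is fixed, the constants $C,c$ do not depend on it.

Define
$$s(t)=(\varepsilon/t)^{1+\gamma}\quad(0<t<1),\qquad s(t)=\frac{\varepsilon\,t^{2+\beta}}{\rho(t)^2}\quad(1\le t<\ell).$$
Since $\ell>\pi$, the function $s$ increases from $\varepsilon$ to $\infty$ on $[1,\ell)$. Let $t_0\in(\varepsilon,1)$ and $T\in(1,\ell)$ solve $s(t_0)=s(T)=s_0$. Then $s\le s_0$ on $[t_0,T]$, and $\rho(T)\ge\sqrt\varepsilon$. Put
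$$T'=T+\tfrac12\rho(T),\qquad\tilde d=\Phi^{-1}\big(\min\{\phi,\Phi(T')\}\big).$$

**Step 1: $\tilde d$ is an approximate distance function.** We claim that $|\nabla\phi|^2\le CF(\phi)$ on $\{\phi<\Phi(T')\}$.

If $\kappa=0$, or at points where $\phi\le\Phi(\ell/2)$, we have $1-\kappa\phi\ge\frac{1-\kappa}2$. There the claim follows from (4.3).

If there are other points, then $T'>\ell/2$, so $T\ge\ell/3$ and
$$\kappa^{-1}-\Phi(T')\ge ca\rho(T)^2\ge ca\varepsilon\ell^{2+\beta}.$$
Apply (2.3) to $\max\phi-\phi$ and use Lemma 5.3. At those points this gives
$$|\nabla\phi|^2\le Ca(\max\phi-\phi)\le Ca(\kappa^{-1}-\phi)\le CF(\phi),$$
where the last step uses $\kappa(\phi-1)\ge\frac{1-\kappa}2$.

The claim shows that $\tilde d$ is $C$-Lipschitz. On $\{0<\tilde d<T'\}$, the chain rule with (4.2), (5.5) and (7.1) gives
$$\Delta\tilde d\le\frac C{\rho(\tilde d)},\qquad\big||\nabla\tilde d|^2-1\big|\le\frac{C\omega^2|\Sigma|}{\rho(\tilde d)^2}. \tag{7.4}$$

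**Step 2: iteration.** Let $(f,h)=(d,\tilde d)$ in case (i), and $(f,h)=(\tilde d,d)$ in case (ii). In both cases
$$\{f<t\}\subset B_{Ct}\qquad\text{for }\varepsilon\le t\le T'.$$
In case (ii) this follows from (7.3) and (7.1). In particular, $h-f\le M_0:=Ct_0$ on $\{f\le t_0\}$.

As long as $t_j\le T$, define
$$r_j=\tfrac14\rho(t_j),\qquad t_{j+1}=t_j+r_j,\qquad M_{j+1}=M_j+6\Theta\,s(t_j)\,r_j .$$
Here $\Theta$ is the constant of Lemma 6.1 for a value $\Lambda=\Lambda(N)$ which we now determine. Assume for the moment that
$$M_{j+1}\le\tfrac14\rho(T)\quad\text{whenever }t_j\le T. \tag{7.5}$$

Fix $j$, and write $t=t_j$, $r=r_j$, $s=s(t_j)$ and $\Omega=\{t<f<t+2r\}$. We have $t+2r\le T'$. Also $\Omega\subset B_{Ct}$, and $\rho(f)\ge\rho(t)/2$ on $\Omega$. On $\Omega\cap\{M_j<h-f<M_{j+1}\}$ we have $h>t$, and (7.5) gives $\ell-h\ge(\ell-t)/4$. So $\rho(h)\ge\rho(t)/4$ there.

By (7.4) and (F6), hypotheses 1 and 2 of Lemma 6.1 therefore hold for any $\mathsf e\ge C\omega^2|\Sigma|/\rho(t)^2$. (On $\{\tilde d=T'\}$ the gradient of $\tilde d$ vanishes a.e.) By Lemma 5.2, on $B_{Ct}$ this quantity is at most $Cs+g$, where $g$ satisfies the following bounds.

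* If $t<1$, then
$$\int_\Omega g^q\le Ct^N(\varepsilon/t)^{q+N}\le Cr^Ns^{q+N-1}.$$
* If $t\ge1$, put $y=t/\rho(t)\ge1$, so that $s=\varepsilon t^\beta y^2$. Then
$$\int_\Omega g^q\le Cy^{2q}t^N(\varepsilon t^\beta)^{q+N}\le Cr^Ny^{2q+N}(\varepsilon t^\beta)^{q+N}\le Cr^Ns^{q+N}\le Cr^Ns^{q+N-1}.$$

This fixes $\Lambda$, and hence $\Theta$, independently of $s_0$.

We now verify (7.5). For $t_j<1$, the increments $M_{j+1}-M_j$ are constant multiples of $\varepsilon(\varepsilon/t_j)^\gamma$, and $t_j=(5/4)^jt_0$. Because $\gamma>0$, their sum is at most $C\varepsilon$. For $t_j\ge1$, the quantity $\rho(t_j)s(t_j)=\varepsilon t_j^{2+\beta}/\rho(t_j)$ grows by a factor of at least $5/4$ at each step. Therefore
$$M_{j+1}\le Ct_0+C\rho(t_j)s(t_j)\mathbf 1_{\{t_j\ge1\}}\le C\varepsilon/s_0+Cs_0\,\rho(T). \tag{7.6}$$
Fix $s_0\le1/(4\Theta)$ small, and then take $\varepsilon_0$ small. Since $\rho(T)\ge\sqrt\varepsilon$, (7.5) follows. From now on $t_0\le C\varepsilon$.

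Lemma 6.1 and induction give $h-f\le M_{j+1}$ on $\{f\le t_{j+1}\}$. By (7.5) and (7.6), for each $t\in[t_0,T]$ there is thus a number $M(t)\ge0$ with $h-f\le M(t)$ on $\{f\le t\}$ and
$$M(t)\le\min\{\tfrac14\rho(T),\,C\rho(t)\},\qquad\rho(t)M(t)\le C\varepsilon\,t(1+t)^{1+\beta}. \tag{7.7}$$

**Step 3: proof of (i) and (ii).** Where $d\le t_0$, we have $|\phi-\psi|\le Cad^2\le Ca\varepsilon d$. So consider a point with $d>t_0$. We may assume $\phi>\psi$ in case (i), and $\psi>\phi$ in case (ii). Then $f\le d$, and $\Phi(f)\le\min(\phi,\psi)$.

Suppose first that $f\le T$, and put $t=\max(f,t_0)\le d$. By (7.7), $\tilde d<T'$ at this point, so $\phi=\Phi(\tilde d)$. Hence
$$|\phi-\psi|=\Phi(h)-\Phi(f)\le Ca\big(\rho(t)+M(t)\big)M(t)\le Ca\varepsilon d\omega^{1+\beta}.$$

Suppose next that $f>T$, so that $d>T$. If $T\le\ell/2$, then $\varepsilon d^\beta\ge s_0$, and $|\phi-\psi|\le Cad^2\le Ca\varepsilon d^{2+\beta}$. If $T>\ell/2$, then Lemma 5.3 gives
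$$|\phi-\psi|\le\kappa^{-1}+Ca\varepsilon\ell^{2+\beta}-\Phi(T)\le Ca\rho(T)^2+Ca\varepsilon\ell^{2+\beta}\le Ca\varepsilon d^{2+\beta}.$$

**Step 4: (i) implies (7.3).** Since $\phi\approx\omega^2$, (7.3) holds where $d\ge R_0$, for some $R_0=R_0(N)$.

Put $z=\psi-\phi$. Then $z(o)=0$ and $|\nabla z|\le Cad$. By (i), $z_-\le Ca\varepsilon d\omega^2$. By (7.2) and (5.1),
$$\Delta z\le N(S_0-Q)-N\kappa z\le g:=N\big(a^2|\Sigma|+|K-1|+z_-\big).$$
By (3.2), $(|K-1|)_{B_r}\le Ca$ for all $r$. For $r\ge\varepsilon$, (3.2) and (F1) also give
$$(|K-1|)_{B_r}\le Ca\varepsilon^{N/2}r^{1-N/2}(1+r)^C\le Ca\varepsilon(1+r)^C.$$
Together with Lemma 5.2, this shows that $(g)_{B_r}\le Ca\varepsilon r^{-1}(1+r)^C$ for every $r>0$. By (F3), for $t\le4R_0^2$,
$$P_tg(o)\le C\sum_{j\ge0}2^{jN}e^{-c4^j}(g)_{B_{2^j\sqrt t}}\le\frac{Ca\varepsilon}{\sqrt t}.$$
In the same way, $P_tz_-(o)\le Ca\varepsilon\sqrt t$. So for $r\le2R_0$, (2.2) gives
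$$c\,(z_+)_{B_r}\le P_{r^2}z_+(o)=P_{r^2}z(o)+P_{r^2}z_-(o)\le Ca\varepsilon r .$$

Let $0<d(x)=r/2\le R_0$, and suppose $\phi(x)-1\le\frac12(\psi(x)-1)$. Then $z(x)\ge car^2$. By the gradient bound, $z\ge car^2$ on a ball $B_{cr}(x)\subset B_r$. Doubling then gives $ar^2\le Ca\varepsilon r$, that is, $r\le C\varepsilon$. This proves (7.3). ∎

## 8. Proofs of the stability results

### Proof of Proposition 2.1

Let $w=\psi^{-(N-2)/2}$ and $z=v-w$. We have $\psi\approx\omega^2$. This follows from (7.1) if $a\ge\frac12$, and from the boundedness of $\omega$ if $a<\frac12$. So Proposition 7.1 gives
$$|z|\le Ca\varepsilon\,\omega^{2-N+\beta}.$$
Since $\kappa\psi^2+2\psi(S_0-\kappa\psi)-F(\psi)=1$, formulas (4.1) and (7.2) give $Lw\le w^p$. Hence
$$-A\Delta z\ge Kv^p-w^p-\kappa z\ge-g,\qquad g:=|K-1|v^p+C\omega^{-2}|z| .$$

For $R=1,2,4,\dots$ put $\Omega_R=\{R/2\le\omega\le4R\}$. Choose $Z=Ca\varepsilon R^{2-N+\beta}$ with $Z\ge\sup_{\Omega_R}|z|$. Let $0\le\chi\le1$ be supported in $\Omega_R$, equal to $1$ on $\{R\le\omega\le2R\}$, and satisfy $|\nabla\chi|\le C/R$. Testing with $\chi^2(Z-z)\ge0$ and using Young's inequality,
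$$\int\chi^2\big(A|\nabla z|^2+\kappa z^2\big)\le CZ^2R^{N-2}+CZ\int_{\Omega_R}|K-1|v^p .$$
The first term on the right is $Ca^2\varepsilon^2R^{2-N+2\beta}$. Since $\nu(\Omega_R)\le CR^{-N}$, the second is at most
$$Ca\varepsilon R^\beta\int_{\Omega_R}|K-1|\,d\nu\le Ca\varepsilon\sqrt\delta\,R^{\beta-N/2}.$$
Both powers of $R$ are negative because $N>2$, and $\sqrt\delta\le a\varepsilon$. Summing over $R$ gives $\|v-w\|_H\le Ca\varepsilon$. With (3.1), this proves the proposition. ∎

### Proof of Theorems A and B

In Theorem A, $X$ is a $1$-space. Theorem B is invariant under multiplication of $m$ by a constant, so there we may assume that $X$ is a $0$-space. By homogeneity and density, we may assume that $u$ is Lipschitz with compact support and $\|u\|_q=1$. With $a=\sqrt A\|\nabla u\|_2$, we then have $\|u\|_H^2-1=a^2\mathcal D(u)$.

Suppose first that $\mathcal D(u)\ge\varepsilon_0^N$. In Theorem B take $\alpha=0$. In Theorem A take $b=0$: by (F2), $\|u-(u)_X\|_q\le Ca$, so $u$ is within $Ca$ of one of the constants $\pm1$ in $W^{1,2}$.

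Otherwise, take any $\varepsilon$ with $\mathcal D(u)^{1/N}<\varepsilon\le\varepsilon_0$, and put $\delta=a^2\varepsilon^N$. Changing the sign of $u$ if necessary, assume that $y=\|u_-\|_q$ satisfies $y^q\le\frac12$. Then $\|u_+\|_H^2\ge(1-y^q)^{2/q}\ge1-y^q$, so
$$\|u_-\|_H^2\le\delta+y^q\le\delta+2^{-2/N}\|u_-\|_H^2 .$$
Thus $\|u-|u|\|_H\le C\sqrt\delta\le Ca\varepsilon$.

Apply Proposition 2.1 to $|u|$, which has the same norms as $u$, and undo the rescaling. If $\kappa=0$, we get a function of the form in Theorem B. If the rescaled parameter is $\kappa\in(0,1)$, we get
$$\Big(\frac{(1+\kappa)-(1-\kappa)\cos d_o}{2\sqrt\kappa}\Big)^{-\frac{N-2}2}=U_{b,o},\qquad b=\frac{1-\kappa}{1+\kappa}.$$
Finally let $\varepsilon\downarrow\mathcal D(u)^{1/N}$. ∎

### Proof of Corollary C

Let $u_t=1+tf$ with $t\downarrow0$. Then $\|u_t\|_q^2=1+(q-1)t^2+o(t^2)$, so $\mathcal D(u_t)\to\eta/(N+\eta)$. By Theorem A there are $b_t,o_t$ with
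$$\limsup_{t\downarrow0}\ t^{-1}\|1+tf-U_{b_t,o_t}\|_{W^{1,2}}\le C\eta^{1/N}.$$
Along a subsequence, $o_t\to o$ and $b_t\to b_0\in[0,1]$. Since $U_{b_t,o_t}\to1$ in $L^2$, we must have $b_0=0$.

In $W^{1,2}$ we have $U_{b,o}=1+\frac{N-2}2b\cos d_o+O(b^2)$ and $\|\cos d_o\|_{W^{1,2}}=1$. Hence $b_t=O(t)$. Passing to a weak limit, we find $\alpha\ge0$ with $\|f-\alpha\cos d_o\|_{W^{1,2}}\le C\eta^{1/N}$. Comparing norms gives $|\alpha-\sqrt{N+1+\eta}|\le C\eta^{1/N}$, and the claim follows. ∎

## 9. Optimality: proof of Theorem D

The examples are spherical suspensions and cones whose tips are rounded at scale $\varepsilon$. Rounding costs $O(\varepsilon^n)$ in the deficit, but it shifts the distance from the tip by an amount of order $\varepsilon$.

**The manifolds.** Let $\kappa\in\{0,1\}$, $\mathsf c=\mathsf c_\kappa$ and $\mathrm{sn}=\mathsf c'$. Fix $\chi\in C_c^\infty((0,1))$ with $0\le\chi\le1$ and $\chi\not\equiv0$. Let $j=j_\varepsilon$ solve
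$$j''+\big(\kappa+\varepsilon^{-2}\chi(t/\varepsilon)\big)j=0,\qquad j(0)=0,\quad j'(0)=1 .$$
As $\varepsilon\to0$, $j(\varepsilon t)/\varepsilon$ converges in $C^1[0,1]$ to the solution of $y''+\chi y=0$ with the same initial data. This solution satisfies $y'(1)\ge\frac12$ and $y(1)-y'(1)=\int_0^1t\chi y\,dt>0$. Hence, for $t\ge\varepsilon$,
$$j(t)=\theta\,\mathrm{sn}(t+\sigma),\qquad\text{where }\theta\to y'(1)\text{ and }\frac\sigma\varepsilon\to\frac{y(1)}{y'(1)}-1>0 .$$

Consider the metric $dt^2+j(t)^2g_{\mathbb S^{n-1}}$. For $\kappa=0$ it is a smooth complete metric on $\mathbb R^n$ with $\mathrm{AVR}=\theta^{n-1}$. For $\kappa=1$, restrict it to $t+\sigma\le\pi/2$ and double it; this gives a smooth metric on $\mathbb S^n$, whose volume we normalize. In both cases $t$ denotes the distance from the original pole.

The sectional curvatures are at least $\kappa$. Indeed $-j''/j\ge\kappa$, and $(1-j'^2)/j^2\ge\kappa$ because $j'^2+\kappa j^2$ is nonincreasing.

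**The functions.** Let $u=(1+\mathsf c(t+\sigma))^{-(n-2)/2}$. As a function of $t+\sigma$, this is an extremal profile of the model $\mathbb R^n$ or $\mathbb S^n$. The caps have volume $O(\varepsilon^n)$. So each integral in the deficit, and the total volume when $\kappa=1$, equals $\theta^{n-1}$ times its model value plus $O(\varepsilon^n)$. Therefore
$$\|\nabla u\|_2\approx1,\qquad\mathcal D(u)=O(\varepsilon^n).$$
For $\kappa=1$, the function $\cos(t+\sigma)$ has mean zero by symmetry. Its normalization $f=(\sqrt{n+1}+O(\varepsilon^n))\cos(t+\sigma)$ has $\eta=O(\varepsilon^n)$.

We show that, for small $\varepsilon$, the distance in $L^1(\{t\le1\})$ from $u$ to any multiple of any bubble is at least $c\varepsilon$. The same holds for the distance from $f$ to any $\sqrt{n+1}\cos d_o$. The norms in A, B and C dominate this distance, so Theorem D follows.

Suppose one of these bounds fails. In the case of $u$, raise both functions to the power $-2/(n-2)$. In each case we obtain, along a sequence $\varepsilon\to0$, points $o$ and numbers $\alpha_0,\alpha_1\ge0$ such that $h=\alpha_0+\alpha_1\mathsf c(d_o)$ satisfies
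$$\varepsilon^{-1}\big(1+\mathsf c(t+\sigma)-h\big)\to0\quad\text{in measure on }\{t\le1\}. \tag{9.1}$$
Identify $\{t\le1\}$ with the Euclidean unit ball through polar coordinates $(t,\xi)$. For small $\varepsilon$ we have $t/3\le j(t)\le t$ there. Let $\tau$ be the distance from $o$ to the pole.

*First, $\tau\to0$ and $\alpha_1\approx1$.* By (9.1), the numbers $\alpha_0$ and $\alpha_1(1+\tau)^2$ are bounded. So $h$ is $C\sqrt{\alpha_1}$-Lipschitz on $\{t\le1\}$, and it converges uniformly to $1+\mathsf c(t)$. This limit is not constant, so $\alpha_1$ stays away from $0$. If $\tau$ did not tend to $0$, moving a fixed small distance from the pole towards $o$ would decrease $h$ by a definite amount. That is impossible, because the limit is minimal at the pole.

*Second, $\tau=o(\varepsilon)$.* Write $o=(\tau,\xi_0)$. Let $t\in[\frac14,\frac12]$ and $\angle(\xi,\xi_0)\le\pi/12$. Since $j(t)\le t$, comparison with the Euclidean distance gives
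$$d_o(t,\xi)\le t-\tau\cos(\pi/12)+O(\tau^2).$$
Since $j(t)\ge t/3$, the function $(t',\xi')\mapsto t'\cos(\frac13\angle(\xi',-\xi))$ has gradient at most $1$ on $\{t'\le1\}$. That region contains the minimizing geodesics from $o$ to $(t,-\xi)$. Hence
$$d_o(t,-\xi)\ge t-\tau\cos(\pi/6).$$
So $h(t,-\xi)-h(t,\xi)\ge c\tau$ on a set whose measure is bounded below. Since $\mathsf c(t+\sigma)$ is radial, (9.1) forces $\tau/\varepsilon\to0$.

*Conclusion.* Since $|d_o-t|\le\tau$, (9.1) now says that
$$\varepsilon^{-1}\big(1+\mathsf c(t+\sigma)-\alpha_0-\alpha_1\mathsf c(t)\big)\to0\quad\text{in measure}.$$
These functions lie in the three-dimensional space with basis $1,\mathsf c,\mathrm{sn}$, so all their coefficients tend to $0$. But the coefficient of $\mathrm{sn}$ is $\mathrm{sn}(\sigma)/\varepsilon$, which has a positive limit. This contradiction proves Theorem D. ∎
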